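# Sharp Hölder and gradient estimates for fully nonlinear equations with $L^p$ data on compact Hermitian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study concave equations $F(\chi+dd^cu)=f$ on a compact Hermitian manifold when only $\|f\|_{L^p}$ is controlled. For every operator that dominates the determinant, we prove $C^\alpha$ estimates for all $\alpha<2/n-2/p$, which is optimal for this class. A refinement gives the optimal Hölder exponent for each complex Hessian equation. For the form-type Calabi–Yau equation in dimension $n\ge3$, we bound the solution in $C^{1,\gamma}$ using only the $L^q$ norm of the volume density, for any $q>2$. There is no gradient bound for $q<2$.

## 1. Introduction

### 1.1 The problem

Let $(X,\omega)$ be a compact connected Hermitian manifold of dimension $n\ge2$, and write $dd^c=i\partial\bar\partial$. Let $\Gamma\subset\mathbb R^n$ be an open, convex, symmetric cone with
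$$(0,\infty)^n\subset\Gamma\subset\{\lambda_1+\dots+\lambda_n>0\}.$$
Let $F\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ be symmetric, concave, homogeneous of degree one, positive in $\Gamma$ and zero on $\partial\Gamma$. We apply $F$ and $\Gamma$ to real $(1,1)$-forms through their eigenvalues with respect to $\omega$.

Fix a smooth form $\chi\in\Gamma$. A function $u$ is *admissible* if it is smooth and $\chi_u:=\chi+dd^cu\in\Gamma$ everywhere.

Guo–Phong–Tong [GPT] and Guo–Phong [GP] extended Kołodziej's $L^\infty$ estimate [Ko] to operators that dominate the determinant. We ask how regular $u$ must be when only $\|F(\chi_u)\|_{L^p}$ is bounded. We assume that, for some $\kappa\in[1/n,1)$ and $c_0>0$,
$$F(\mu)\ge c_0\,\mu_1^{\kappa}\,(\mu_2\cdots\mu_n)^{\frac{1-\kappa}{n-1}}\qquad\text{whenever }\mu_1\ge\dots\ge\mu_n>0. \tag{$D_\kappa$}$$
The weakest case, $\kappa=1/n$, is determinant domination. It follows from the condition $\prod_i\partial F/\partial\lambda_i\ge c$ of [GPT], by Euler's identity and the AM–GM inequality.

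### 1.2 Previous results

*Monge–Ampère equation.* Let the density be in $L^q$, and put $q'=q/(q-1)$. The range $\alpha<2/(1+nq')$ was obtained on Kähler manifolds in [DDGHKZ], and on Hermitian manifolds by Lu–Phung–Tô [LPT]. Hu and Zhou [HZ] recently showed that the optimal threshold on Kähler manifolds is $2/(nq')$.

*Other operators.* For the $m$-Hessian equation with density in $L^q$, Lu [Lu] obtained
$$\alpha<\frac{2(mq-n)}{mnq+2mq-2n}$$
on rational homogeneous manifolds. Cheng and Xu [CX] treated the class of [GPT] on Kähler manifolds of nonnegative bisectional curvature, with $\alpha<\frac{p-n}{2(p-n+pn)}$. More recently, Xu [Xu] proved a Hölder estimate for complex Hessian equations on compact Hermitian manifolds. I know that work only through citations, such as [CL], and I do not claim Hölder continuity with an unspecified exponent as new.

*Gradient estimates.* See [TW2, Sz] for proofs by blow-up, and [CL, GS] for recent proofs without it. All gradient estimates for these degenerate equations that I know require some regularity of the right-hand side beyond integrability.

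### 1.3 Results

For $n<p<\infty$, put
$$a_*=\min\Big\{2\kappa-\frac2p,\ 2-\frac{2n}p\Big\}.$$
For $1<t<2$ we write $C^t=C^{1,t-1}$.

**Theorem 1.** Assume $(D_\kappa)$. Let $u$ be admissible, with $\sup_Xu=0$ and $\|F(\chi_u)\|_{L^p}\le N$.

1. For every $0<\alpha<\min\{a_*,1\}$, we have $\|u\|_{C^\alpha}\le C$.
2. If $a_*>1$, then $\|u\|_{C^{1,\gamma}}\le C$ for every $0<\gamma<\frac{a_*-1}{a_*+1}$.

The constant depends only on $X,\omega,\chi,F,p,N$ and the exponent.

**Theorem 2.** Let $0<\alpha<2$. In each of the following cases there is a family of admissible functions, with $\sup u=0$ and $\|F(\chi_u)\|_{L^p}$ bounded, that is unbounded in $C^\alpha$.

1. $\alpha>2-2n/p$.
2. $\alpha>2\kappa-2/p$, the form $\chi$ is Kähler, and
$$F(1,t,\dots,t)\le Ct^{1-\kappa}\qquad(0<t\le1). \tag{1.1}$$

The following operators satisfy both $(D_\kappa)$ and (1.1), as we check in §7.

| Operator | $\kappa$ |
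|---|---|
| $\sigma_m^{1/m}$, for $2\le m\le n$ | $1/m$ |
| $\prod_{i_1<\dots<i_k}(\lambda_{i_1}+\dots+\lambda_{i_k})^{1/\binom nk}$, for $1\le k\le n-1$ | $k/n$ |

In particular, $2/n-2/p$ is the optimal threshold for the class of operators dominating the determinant.

The case $k=n-1$ is the form-type Calabi–Yau equation, or Monge–Ampère equation for $(n-1)$-plurisubharmonic functions [FWW, TW2].

**Corollary 3.** Let $n\ge3$, and let $\omega_0$ be a Hermitian metric. Suppose that $u$ is smooth, $\sup u=0$, and
$$\tilde\omega:=\omega_0+\tfrac1{n-1}\big((\operatorname{tr}_\omega dd^cu)\,\omega-dd^cu\big)>0,\qquad \tilde\omega^n=\varrho\,\omega^n,\qquad\|\varrho\|_{L^q}\le N.$$

- If $q>2$, then $u$ is uniformly bounded in $C^{1,\gamma}$ for some $\gamma=\gamma(n,q)>0$.
- If $1<q\le2$, then $u$ is uniformly bounded in $C^\alpha$ for every $\alpha<2-2/q$.

On every such manifold, the $C^\alpha$ estimate fails for $\alpha>2-2/q$. In particular, there is no gradient estimate for $q<2$.

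**Corollary 4.** Let $2\le m\le n$ and $q>n/m$, and let $0\le\varrho\in L^q$ have positive integral. Every continuous weak solution, in the sense of [KN], of
$$(\omega+dd^cu)^m\wedge\omega^{n-m}=\varrho\,\omega^n$$
belongs to $C^\alpha(X)$ for all
$$\alpha<\min\Big\{\frac2m\Big(1-\frac1q\Big),\ 2-\frac{2n}{mq}\Big\}.$$
This threshold is optimal whenever $\omega$ is Kähler.

To my knowledge, among these equations the optimal exponent was previously known only for the Monge–Ampère equation on Kähler manifolds [HZ]. For $m<n$, Corollary 4 is new even on $\mathbb P^n$. For bounded densities it gives the threshold $2/m$, whereas [Lu] gives $2/(n+2)$.

We do not treat the endpoint $\alpha=a_*$, and we do not claim that the value of $\gamma$ in Theorem 1(2) is optimal.

### 1.4 Method and credits

We start from the scheme of [Lu], which builds on [EGZ, DK2]. An auxiliary Monge–Ampère equation yields a stability estimate. That estimate gives compactness in $C^0$ and allows a solution to be compared with a regularization of itself.

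In [Lu] the regularization comes from a group action. Here we obtain it by solving
$$G(\chi_v)=\delta^{-2}(v-w),$$
where $w$ is a mollification of $u$. Up to a barrier term, $G(A)$ is the largest trace of a semipositive form that can be subtracted from $A$ without leaving $\overline\Gamma$. This choice has two effects. The semipositive form improves the Monge–Ampère comparison to the sharp exponent. Also $\partial G/\partial\lambda_i\ge1$, which makes $v$ smoother than $w$.

Pointwise comparison with a Monge–Ampère potential is used in [GPT, GL]. Regularization by a nonlinear equation is used in [Be] and, through a Kähler–Ricci flow, in [HZ]. Our second-order estimate adapts the test function of Hou–Ma–Wu [HMW] and Székelyhidi [Sz]. As in [CL, GS], no Liouville theorem is needed.

## 2. Preliminaries

We write $\|\cdot\|$ for the supremum norm, $\Delta h=\operatorname{tr}_\omega dd^ch$, and $|\nabla h|^2=g^{k\bar l}h_kh_{\bar l}$. Fix $\tau\in(0,1]$ such that $\chi-3\tau\omega\in\Gamma$ on $X$.

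### 2.1 Standard facts

A smooth symmetric concave function $G$ of the eigenvalues is a smooth concave function of the Hermitian matrix [CNS, Sz]. At a diagonal matrix with $\lambda_1\ge\dots\ge\lambda_n$, its differential is $\operatorname{diag}(G_i)$, where $G_i=\partial G/\partial\lambda_i$. We have $G_1\le\dots\le G_n$, with $G_i=G_j$ if $\lambda_i=\lambda_j$. For Hermitian $Z$,
$$D^2G(Z,Z)\le-2\sum_{i:\,\lambda_i<\lambda_1}\frac{G_i-G_1}{\lambda_1-\lambda_i}|Z_{i\bar1}|^2. \tag{2.1}$$
The forms in $\overline\Gamma$ make up a convex cone containing the semipositive forms. On this cone, $F(A+B)\ge F(A)+F(B)$.

We also use the following results.

**(E1)** Rescaled interior $W^{2,q}$ estimates give, for $0\le t<2$ and $0<\rho\le1$,
$$\|h\|_{C^t}\le C_t\,\rho^{-t}\big(\|h\|+\rho^2\|\Delta h\|\big).$$
Taking $t=1$ and optimizing in $\rho$ gives
$$\|\nabla h\|^2\le C\|h\|\big(\|h\|+\|\Delta h\|\big). \tag{2.2}$$

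**(E2)** The smooth functions with $\sup h=0$ and $\Delta h\ge-C$ form a relatively compact subset of $L^1(X)$.

**(E3)** (Evans–Krylov estimate [TWWY].) Let $G$ be smooth, symmetric and concave on $\Gamma$, with all $G_i>0$. Suppose that $\|v\|$ and $\|G(\chi_v)\|_{C^1}$ are bounded, and that the eigenvalues of $\chi_v$ stay in a fixed compact subset of $\Gamma$. Then $v$ is bounded in $C^{2,\gamma'}$ for some $\gamma'>0$.

**(E4)** For smooth $g>0$, there are a smooth $\psi$ and a constant $b>0$ with $\omega_\psi:=\omega+dd^c\psi>0$ and $\omega_\psi^n=bg\,\omega^n$ [TW1]. For $q>1$, the oscillation of $\psi$ is bounded in terms of an upper bound for $\|bg\|_{L^q}$ [DK1].

On the closed unit ball, for smooth $g>0$, the problem $(dd^c\varphi)^n=g\,dV$ with zero boundary values has a smooth plurisubharmonic solution [CKNS]. It satisfies $\|\varphi\|\le C_q\|g\|_{L^q}^{1/n}$ [Ko].

### 2.2 Two known lemmas

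**Lemma 5** (cf. [GL]). Given $q>1$ and $N'$, there is $c>0$ with the following property. For each continuous $g\ge0$ with $\|g\|_{L^q}\le N'$, there is a smooth $\psi$ such that
$$-1\le\psi\le0,\qquad\omega_\psi>0,\qquad\omega_\psi^n\ge cg\,\omega^n.$$

*Proof.* Choose a smooth $\tilde g$ with $g+1\le\tilde g\le g+2$. Solve $\omega_\psi^n=b\tilde g\,\omega^n$ with $\sup\psi=0$. Evaluating at a maximum of $\psi$ gives $b\le1$, so $\|\psi\|\le C$.

To bound $b$ from below, take a coordinate unit ball centred at a minimum of $\psi$, on which $c_1dd^c|z|^2\le\omega\le c_1^{-1}dd^c|z|^2$ with $c_1>0$ uniform. Solve $(dd^c\varphi)^n=2b\tilde g\,\omega^n$ there, with zero boundary values. Then $\|\varphi\|\le Cb^{1/n}$.

If $Cb^{1/n}<c_1$, the function $\psi+c_1|z|^2-\varphi$ has an interior minimum. At that point $\omega_\psi\ge dd^c\varphi\ge0$, so $b\tilde g\ge2b\tilde g$, which is absurd. Hence $b\ge c$.

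Finally, replace $\psi$ by $\psi/C$ with $C\ge1$ large, and use $\omega_{\psi/C}\ge\omega_\psi/C$. ∎

For continuous $u$, define
$$E_u(\rho)=\inf_{v\in C^\infty(X)}\big(\|u-v\|+\rho^2\|\Delta v\|\big).$$

**Lemma 6.** For $\beta\in(0,2)\setminus\{1\}$,
$$\|u\|_{C^\beta}\le C\Big(\|u\|+\sup_{0<\rho\le1}\rho^{-\beta}E_u(\rho)\Big).$$

*Proof.* Normalize the bracket to be $1$, and put $\rho_j=2^{-j}$. Choose $v_j$, with $v_0=0$, such that $\|u-v_j\|+\rho_j^2\|\Delta v_j\|\le2\rho_j^\beta$. Then $u=\sum_jh_j$, where $h_j=v_{j+1}-v_j$. By (E1), $\|h_j\|_{C^t}\le C_t\rho_j^{\beta-t}$.

If $\beta<1$ and $d=\operatorname{dist}(x,y)$, then
$$|u(x)-u(y)|\le C\sum_j\min\{\rho_j^\beta,\ d\rho_j^{\beta-1}\}\le Cd^\beta.$$
If $\beta>1$, apply the same summation to $\nabla h_j$, using $t=1$ and a fixed $t\in(\beta,2)$. ∎

## 3. The comparison lemma

Let $\mathcal U$ be the set of admissible $u$ with $\sup u=0$ and $\|F(\chi_u)\|_{L^p}\le N$. Fix $a\in(0,a_*)$ with $a\neq1$. Choose $s\in(n,p)$ such that
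$$a=\min\{2\kappa-2/s,\ 2-2n/s\}.$$
Unless stated otherwise, constants depend only on $X,\omega,\chi,F,p,N,a$.

For $\lambda\in\overline\Gamma$, define
$$H_0(\lambda)=\max\Big\{\sum_i\mu_i:\ \mu\in[0,\infty)^n,\ \lambda-\mu\in\overline\Gamma\Big\}.$$
The constraint set is nonempty and compact, and $0\le H_0(\lambda)\le\sum_i\lambda_i$. The function $H_0$ is symmetric and concave. Directly from the definition,
$$H_0(\lambda+\mu)\ge H_0(\lambda)+\sum_i\mu_i\qquad\text{for }\mu\in[0,\infty)^n. \tag{3.1}$$

**Lemma 7.** Let $u\in\mathcal U$, let $v$ be admissible, and let $0<\varepsilon\le1/2$. There is a point $x\in X$ such that
$$\sup_X(v-u)\le(v-u)(x)+\varepsilon(1+\operatorname{osc}v), \tag{3.2}$$
$$H_0(\chi_v+\varepsilon\tau\omega)(x)\le C\varepsilon^{1-2/a}, \tag{3.3}$$
$$|v-u|(x)\le C\varepsilon^{-2np/(as)}\|v-u\|_{L^1}. \tag{3.4}$$

*Proof.* Put
$$f=F(\chi_u),\qquad g_0=\big(|v-u|/\|v-u\|_{L^1}\big)^{s/p},$$
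with $g_0=0$ if $v=u$. The function $g=f^s+g_0$ satisfies $\|g\|_{L^{p/s}}\le N^s+1$. Take $\psi$ from Lemma 5 for this $g$.

Let $x$ be a maximum point of $(1-\varepsilon)v+\varepsilon\tau\psi-u$. This gives (3.2). At $x$ we also have
$$\chi_u\ge(1-\varepsilon)(\chi_v+\varepsilon\tau\omega)+\varepsilon(\chi-3\tau\omega)+\varepsilon\tau(\omega+\omega_\psi).$$
By the definition of $H_0$, there is a form $P\ge0$ at $x$ with
$$\operatorname{tr}_\omega P=H_0(\chi_v+\varepsilon\tau\omega),\qquad\chi_v+\varepsilon\tau\omega-P\in\overline\Gamma.$$
Set $Q=(1-\varepsilon)P+\varepsilon\tau(\omega+\omega_\psi)$. Then $\chi_u-Q\in\overline\Gamma$, so $f(x)\ge F(Q)$.

Let $T$ be the largest eigenvalue of $Q/\varepsilon$, and let $Y$ be the geometric mean of the others. Then $\tau\le Y\le T$. Lemma 5 and $(D_\kappa)$ give
$$TY^{n-1}\ge c\big(f(x)^s+g_0(x)\big),\qquad f(x)\ge c_0\,\varepsilon\,T^\kappa Y^{1-\kappa}.$$
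Consequently
$$T^{\kappa s-1}\,Y^{(1-\kappa)s-n+1}\le C\varepsilon^{-s}.$$
If the exponent of $Y$ is nonnegative, use $Y\ge\tau$. Otherwise use $Y\le T$. In both cases,
$$T^{\min\{\kappa s-1,\ s-n\}}\le C\varepsilon^{-s}.$$
The exponent on the left is $as/2$, so $T\le C\varepsilon^{-2/a}$.

Now (3.3) follows from $\operatorname{tr}_\omega P\le2n\varepsilon T$, and (3.4) follows from $g_0(x)\le CT^n$. ∎

**Lemma 8.** The set $\mathcal U$ is relatively compact in $C^0(X)$. In particular,
$$M_0:=\sup_{u\in\mathcal U}\|u\|<\infty,\qquad\lim_{\rho\to0}\ \sup_{u\in\mathcal U}E_u(\rho)=0. \tag{3.5}$$

*Proof.* By (3.2) and (3.4), we have the stability estimate
$$\sup(v-u)\le\varepsilon(1+\operatorname{osc}v)+C\varepsilon^{-2np/(as)}\|v-u\|_{L^1}.$$
Taking $v=0$ and $\varepsilon=1/2$, and using (E2), gives $M_0<\infty$.

Applying the estimate to pairs in $\mathcal U$, in both orders, shows that every $L^1$-Cauchy sequence in $\mathcal U$ is uniformly Cauchy. By (E2), $\mathcal U$ is relatively compact in $C^0$.

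Thus, for each $\sigma>0$, finitely many $C^0$-balls of radius $\sigma$ with smooth centres cover $\mathcal U$. This gives $E_u(\rho)\le\sigma+C_\sigma\rho^2$ for all $u\in\mathcal U$. ∎

## 4. A second-order estimate

The constant in the next proposition does not depend on the operator $G$.

**Proposition 9.** Let $G$ be smooth, symmetric and concave on $\Gamma$, with $G_i\ge1$ for all $i$ and $G(\chi-\tau\omega)\ge0$ on $X$. Let $w$ be smooth and $\delta>0$. Suppose that $v$ is admissible, $\operatorname{osc}v\le M$, and
$$G(\chi_v)=h:=\delta^{-2}(v-w).$$
Let $\Lambda$ be the maximum over $X$ of the largest eigenvalue of $\chi_v$, and put
$$K=1+\|\nabla v\|^2+\|\nabla w\|^2,\qquad W=1+\|dd^cw\|,\qquad D=1+\|v-w\|.$$
Then
$$\Lambda\le C_*\Big(K+\delta^{-1}(KD)^{1/2}+(\delta^{-2}KW)^{1/3}\Big), \tag{4.1}$$
where $C_*$ depends only on $X,\omega,\chi,\tau,M$.

*Proof.* Write $A=\chi_v$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Their sum is positive, so $|\lambda_i|\le n\lambda_1$.

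**The test function.** For $0\le t\le K$, set $\phi(t)=-\frac12\log\big(1-\frac t{2K}\big)$. Then
$$\frac1{4K}\le\phi'\le\frac1{2K},\qquad\phi''=2(\phi')^2.$$
Let $B\ge M+1$ be a constant to be chosen, and put $\theta=1/(12B^2)$. With $\tilde v=v-\min v$, consider
$$\Phi=\log\lambda_1+\phi(|\nabla v|^2)-B\tilde v+\tfrac12\tilde v^2.$$
The last three terms are bounded in terms of $B$ and $M$. It therefore suffices to bound $\lambda_1$ at a maximum point $x_0$ of $\Phi$. We may assume that $\theta\lambda_1^2\ge1$ there. Until $B$ is chosen, the constants $C$ and $O(\cdot)$ depend only on $X,\omega,\chi$.

Choose holomorphic coordinates centred at $x_0$ such that, at $x_0$,
$$g_{i\bar j}=\delta_{ij},\qquad A_{i\bar j}=\lambda_i\delta_{ij},\qquad\partial_1g_{i\bar j}=0\quad\text{for all }i,j.$$
The last condition is obtained by substituting $z^j+\frac12\sum c^j_{kl}z^kz^l$ for $z^j$, where $c^j_{1i}=c^j_{i1}=-\partial_1g_{i\bar j}(x_0)$ and the other coefficients vanish. Derivatives of $g$ and $\chi$ at $x_0$ remain uniformly bounded. Subscripts on $v$ and $h$ denote ordinary partial derivatives.

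Near $x_0$ we have $A_{1\bar1}/g_{1\bar1}\le\lambda_1$, with equality at $x_0$. So we may replace $\lambda_1$ in $\Phi$ by this quotient and still have a local maximum at $x_0$. At that point, put
$$L=\sum_iG_i\partial_i\partial_{\bar i},\qquad\mathcal G=\sum_iG_i,\qquad S=\sum_iG_i\lambda_i^2,$$
$$\xi_i=\lambda_1^{-1}\partial_iA_{1\bar1},\qquad\zeta_i=\phi'\,\partial_i|\nabla v|^2.$$
The first-order condition is $\xi_i=-\zeta_i+(B-\tilde v)v_i+O(1)$. Hence
$$|\xi_i|^2\le2|\zeta_i|^2+4B^2|v_i|^2+C. \tag{4.2}$$

**The eigenvalue term.** In matrix form, the equation is $G(g^{-1/2}Ag^{-1/2})=h$. Apply $\partial_1\partial_{\bar1}$. Since $\partial_1g=\partial_{\bar1}g=0$ at $x_0$, inequality (2.1), used in the two real directions of $z^1$, gives
$$\sum_iG_i\,\partial_1\partial_{\bar1}A_{i\bar i}\ge h_{1\bar1}+\sum_{\lambda_i<\lambda_1}\frac{G_i-G_1}{\lambda_1-\lambda_i}|\partial_1A_{i\bar1}|^2-C\lambda_1\mathcal G.$$
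Since $A_{i\bar j}=\chi_{i\bar j}+v_{i\bar j}$, we have
$$\partial_1\partial_{\bar1}A_{i\bar i}=\partial_i\partial_{\bar i}A_{1\bar1}+O(1),\qquad\partial_1A_{i\bar1}=\lambda_1\xi_i+O(1),\qquad h_{1\bar1}\ge-C\delta^{-2}W.$$
Therefore
$$L\log\frac{A_{1\bar1}}{g_{1\bar1}}\ge\sum_{\lambda_i<\lambda_1}\frac{\lambda_1(G_i-G_1)}{\lambda_1-\lambda_i}\big|\xi_i+O(\lambda_1^{-1})\big|^2-\sum_iG_i|\xi_i|^2-C\mathcal G-\frac{CW}{\delta^2\lambda_1}. \tag{4.3}$$

Let $I=\{i:\ G_1<\theta G_i\text{ and }\lambda_i\ge-\theta\lambda_1\}$.

For $i\in I$ we have $\lambda_i<\lambda_1$ and
$$\frac{\lambda_1(G_i-G_1)}{\lambda_1-\lambda_i}\ge\frac{1-\theta}{1+\theta}\,G_i\ge(1-2\theta)G_i.$$
Also $|\xi_i+O(\lambda_1^{-1})|^2\ge(1-\theta)|\xi_i|^2-C$, because $\theta\lambda_1^2\ge1$. By (4.2) and the choice of $\theta$, the contribution of $i$ to the two sums in (4.3) is at least
$$-3\theta G_i|\xi_i|^2-CG_i\ge-G_i\big(2|\zeta_i|^2+|v_i|^2+C\big).$$

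For $i\notin I$, either $G_i\le G_1/\theta$ or $\lambda_i^2\ge\theta^2\lambda_1^2$. In both cases $G_i\le S/(\theta^2\lambda_1^2)$. Discard the nonnegative term in the first sum. By (4.2), the contribution of $i$ is at least
$$-G_i\big(2|\zeta_i|^2+C\big)-\frac{4B^2K}{\theta^2\lambda_1^2}S.$$

Summing over $i$ gives
$$L\log\frac{A_{1\bar1}}{g_{1\bar1}}\ge-\sum_iG_i\big(2|\zeta_i|^2+|v_i|^2\big)-\frac{4nB^2K}{\theta^2\lambda_1^2}S-C\mathcal G-\frac{CW}{\delta^2\lambda_1}. \tag{4.4}$$

**The gradient term.** Differentiating the equation once gives
$$\sum_iG_iv_{i\bar ik}=h_k+O\Big(\mathcal G+\sum_iG_i|\lambda_i|\Big),\qquad|h_k|\le2\delta^{-2}\sqrt K.$$
Put $V_i^2=\sum_k(|v_{ki}|^2+|v_{k\bar i}|^2)$. Direct differentiation gives
$$\partial_i\partial_{\bar i}|\nabla v|^2\ge V_i^2+2\operatorname{Re}\sum_kv_{i\bar ik}v_{\bar k}-C\sqrt K\,V_i-CK.$$
Since $V_i\ge|\lambda_i|-C$, Young's inequality yields
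$$L|\nabla v|^2\ge\tfrac12S-CK\mathcal G-C\delta^{-2}K.$$
Hence
$$L\phi(|\nabla v|^2)\ge2\sum_iG_i|\zeta_i|^2+\frac S{8K}-C\mathcal G-C\delta^{-2}. \tag{4.5}$$

**The zeroth-order term.** By concavity,
$$0\le G(\chi-\tau\omega)\le h+\sum_iG_i(\chi_{i\bar i}-\tau-\lambda_i)=h-Lv-\tau\mathcal G.$$
Thus $-Lv\ge\tau\mathcal G-\delta^{-2}D$, and
$$L\big(-B\tilde v+\tfrac12\tilde v^2\big)\ge\sum_iG_i|v_i|^2+(B-M)\tau\mathcal G-B\delta^{-2}D. \tag{4.6}$$

**Conclusion.** Adding (4.4), (4.5) and (4.6) gives
$$0\ge\Big(\frac1{8K}-\frac{4nB^2K}{\theta^2\lambda_1^2}\Big)S+\big((B-M)\tau-C\big)\mathcal G-C\delta^{-2}\Big(BD+\frac W{\lambda_1}\Big).$$
Choose $B$ so that the coefficient of $\mathcal G$ is nonnegative. Then either $\lambda_1\le8\sqrt n\,B\theta^{-1}K$, or the coefficient of $S$ is at least $1/(16K)$. In the latter case, $G_1\ge1$ gives
$$\lambda_1^2\le S\le CK\delta^{-2}\big(BD+W/\lambda_1\big).$$
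Each alternative implies (4.1). ∎

## 5. The regularization

**Proposition 10.** There are constants $\varepsilon_0\in(0,1/2]$ and $C$ with the following property. Let $u\in\mathcal U$, $0<\varepsilon\le\varepsilon_0$ and $\delta=\varepsilon^{1/a}$. Let $w$ be smooth, with $u\le w\le u+\varepsilon$. Then there is an admissible $v$ such that
$$u\le v\le u+C\varepsilon$$
and, with $\Lambda,K,W$ defined as in Proposition 9,
$$\Lambda\le C\Big(K+\delta^{-1}K^{1/2}+(\delta^{-2}KW)^{1/3}\Big). \tag{5.1}$$

*Proof.* **The operator.** Let $\mathsf k$ be a smooth, permutation-invariant probability density with compact support in $(0,\varepsilon\tau)^n$. On $\Gamma$, define
$$H(\lambda)=\int H_0(\lambda+\mu)\,\mathsf k(\mu)\,d\mu.$$
This function is smooth, symmetric and concave. By (3.1),
$$H_i\ge1,\qquad0<H(\lambda)\le H_0\big(\lambda+\varepsilon\tau(1,\dots,1)\big).$$
Set
$$G=H-\frac\eta F,$$
where $\eta>0$ is so small that $G(\chi_u)\ge0$ and $G(\chi-\tau\omega)\ge0$ on $X$. The function $-1/F$ is concave and nondecreasing in each variable. Hence $G$ satisfies the hypotheses of Proposition 9.

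For $t\in[0,1]$, consider the equation
$$G(\chi_v)=\delta^{-2}(v-w_t),\qquad w_t=(1-t)\big(u-\delta^2G(\chi_u)\big)+tw. \tag{5.2}$$
At $t=0$ it is solved by $v=u$. Its linearization is an elliptic operator with zeroth-order coefficient $-\delta^{-2}$, and is therefore invertible. So the set of $t$ for which (5.2) has an admissible solution is open. We show that it is also closed.

**The uniform estimate.** Let $v$ solve (5.2). At a minimum of $v-u$ we have $\chi_v\ge\chi_u$, and so
$$v\ge w_t+\delta^2G(\chi_u)\ge u$$
at that point. Hence $v\ge u$ on $X$.

Let $x$ be the point given by Lemma 7. Since $w_t\le u+\varepsilon$ and $G\le H$, inequality (3.3) gives
$$(v-u)(x)\le\varepsilon+\delta^2H_0(\chi_v+\varepsilon\tau\omega)(x)\le\varepsilon+C\delta^2\varepsilon^{1-2/a}\le C\varepsilon.$$
Moreover $\operatorname{osc}v\le M_0+\sup(v-u)$. Using (3.2) and $\varepsilon\le1/2$, we obtain
$$0\le v-u\le C_1\varepsilon. \tag{5.3}$$
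Require $C_1\varepsilon_0\le1$. Then Proposition 9 applies with $M=M_0+1$, which fixes $C_*$.

**Closedness.** In this step, $C'$ may depend on $u,w,\varepsilon,G$, but not on $t$. We have $\|\Delta v\|\le n\Lambda+C$. Applying (2.2) to $v-u$ and using (5.3) gives
$$\|\nabla v\|^2\le C_2\,\varepsilon\Lambda+C',$$
where $C_2$ depends only on the fixed data. Require also $C_*C_2\varepsilon_0\le1/2$. Then (4.1), applied with $w_t$, gives
$$\Lambda\le\tfrac12\Lambda+C'(1+\Lambda)^{1/2}.$$
So $\Lambda$ and $\|\nabla v\|$ are bounded independently of $t$.

By (5.2), $\eta/F(\chi_v)\le C'$. Thus the eigenvalues of $\chi_v$ stay in a compact subset of $\Gamma$. Estimate (E3) and Schauder theory bound all derivatives of $v$ independently of $t$. This proves closedness.

Take the solution at $t=1$. It satisfies (5.3) and $D\le2$, so (4.1) gives (5.1). ∎

## 6. Proof of Theorem 1

Define
$$(\beta,b)=\begin{cases}(a,\ 1)&\text{if }a<1,\\[2pt]\big(\frac{2a}{1+a},\ \frac{1+a}{2a}\big)&\text{if }a>1.\end{cases}$$
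In both cases,
$$b=\min\{1,1/\beta\}>\tfrac12,\qquad1+\frac1a-b=\frac1\beta. \tag{6.1}$$
Since $a\in(0,a_*)\setminus\{1\}$ is arbitrary, it suffices to bound $\mathcal U$ in $C^\beta$.

**Step 1: mollification.** Let $u\in\mathcal U$ and put $R=1+C_3\|u\|_{C^\beta}$, where $C_3$ is a large fixed constant. This number is finite because $u$ is smooth.

For $0<r\le1$, put $\varepsilon=Rr^\beta$. Mollify $u$ at scale $r$, using a partition of unity and an even kernel, and add $\varepsilon/2$. If $C_3$ is large enough, the resulting smooth function $w$ satisfies
$$u\le w\le u+\varepsilon,\qquad1+\|dd^cw\|\le C\varepsilon r^{-2},\qquad1+\|\nabla w\|\le C\varepsilon^br^{-1}. \tag{6.2}$$
For $\beta<1$, the last inequality is the usual bound $CRr^{\beta-1}$. For $\beta>1$, it follows from interpolation and (3.5):
$$\|\nabla w\|\le C\|u\|_{C^1}\le C\|u\|^{1-1/\beta}\|u\|_{C^\beta}^{1/\beta}\le CR^{1/\beta}=C\varepsilon^br^{-1}.$$

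**Step 2: the gain.** Suppose that $\varepsilon\le\varepsilon_0$. Take $v$ from Proposition 10, and write $\Lambda=y\,\varepsilon r^{-2}$. Applying (2.2) to $v-w$, and using (6.2) and $\varepsilon\le\varepsilon^b$, gives
$$K\le C\varepsilon^{2b}r^{-2}(1+y),\qquad W\le C\varepsilon r^{-2}.$$
By (6.1),
$$\varepsilon^{b-1}\,r/\delta=r\varepsilon^{-1/\beta}=R^{-1/\beta}.$$
Multiplying (5.1) by $r^2/\varepsilon$ therefore yields
$$y\le C\Big(\varepsilon^{2b-1}(1+y)+R^{-1/\beta}(1+y)^{1/2}+R^{-2/(3\beta)}(1+y)^{1/3}\Big).$$
In particular,
$$\frac y{1+y}\le C\big(\varepsilon^{2b-1}+R^{-2/(3\beta)}\big).$$

Consequently, for each $J\ge1$ there are $\varepsilon_1\in(0,\varepsilon_0]$ and $R_1$, depending only on $J$ and the data, such that $y\le J^{-2}$ whenever $\varepsilon\le\varepsilon_1$ and $R\ge R_1$. In that case, if $\rho=Jr\le1$, then
$$E_u(\rho)\le C\varepsilon+C\rho^2(1+\Lambda)\le C_4\big(J^{-\beta}R+1\big)\rho^\beta, \tag{6.3}$$
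with $C_4$ independent of $J$.

**Step 3: absorption.** By Lemma 6 and (3.5),
$$R\le C_5\Big(1+\sup_{0<\rho\le1}\rho^{-\beta}E_u(\rho)\Big). \tag{6.4}$$
Put $\sigma=1/(2C_5)$. Choose $J\ge1$ with $C_4J^{-\beta}\le\sigma$. This fixes $\varepsilon_1$ and $R_1$. By (3.5), choose $\rho_0\in(0,1]$, independent of $u$, such that $E_u(\rho)\le\sigma\varepsilon_1$ for $\rho\le\rho_0$.

If $R<R_1$, we are done. Otherwise, let $0<\rho\le1$ and $r=\rho/J$. At least one of the following cases applies.

- If $Rr^\beta\le\varepsilon_1$, then (6.3) gives $E_u(\rho)\le(\sigma R+C_4)\rho^\beta$.
- If $Rr^\beta>\varepsilon_1$ and $\rho\le\rho_0$, then $E_u(\rho)\le\sigma\varepsilon_1\le\sigma R\rho^\beta$.
- If $\rho>\rho_0$, then $E_u(\rho)\le M_0\le M_0\rho_0^{-\beta}\rho^\beta$.

Substituting into (6.4) gives $R\le R/2+C$. This proves Theorem 1. ∎

## 7. Sharpness and the corollaries

### Proof of Theorem 2

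In each case we construct a uniformly convergent family. The normalization $\sup u=0$ is then achieved by adding bounded constants.

**Case 1.** Choose $\ell$ with $2-2n/p<\ell<\alpha$. Let $\vartheta$ be a cutoff function in a coordinate ball, equal to $1$ near the origin. Put
$$u_t=c\,\vartheta(z)\,(|z|^2+t)^{\ell/2},\qquad0<t\le1.$$
The last factor is plurisubharmonic, and its derivatives are uniformly bounded away from the origin. So $u_t$ is admissible for a small fixed $c>0$.

In the ball, $\chi_{u_t}\le C|z|^{\ell-2}\omega$. Hence $F(\chi_{u_t})\le C|z|^{\ell-2}$, which lies in $L^p$. As $t\to0$, the functions $u_t$ converge uniformly to a function equal to $c|z|^\ell$ near the origin. Since $\ell<\alpha$, their $C^\alpha$ norms are unbounded.

**Case 2.** We use a singularity along a piece of a hypersurface, in the spirit of the Monge–Ampère examples of [Pl, GKZ]. Choose $\ell$ with $2\kappa-2/p<\ell<\alpha$. Then choose an integer $j\ge3$ such that
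$$\ell-2\kappa-4/j>-2/p. \tag{7.1}$$
On $\mathbb C^n$, for $0<t\le1$, put
$$d=(|z_1|^2+t)^{1/2},\qquad h=(|z|^2-1)_+^j.$$
For $x,y\ge0$, let
$$\mathsf M(x,y)=\int\max\{x,\theta y\}\,\mathsf k(\theta)\,d\theta,$$
where $\mathsf k$ is a smooth probability density of mean $1$, compactly supported in $(1/2,2)$. The function $\mathsf M$ is convex, nondecreasing in each variable, homogeneous of degree one, and smooth away from the origin. It equals $x$ when $x\ge2y$, and $y$ when $y\ge2x$.

Thus $U_t=\mathsf M(d^\ell,h)$ is smooth and plurisubharmonic on the ball $B_3$. It equals $d^\ell$ near $\overline{B}_1$, and equals $h$ on $B_3\setminus B_2$.

*Gluing.* Since $\chi$ is Kähler, it has a local potential of the form $|z|^2+O(|z|^3)$. After dilating coordinates, we obtain a chart containing $\overline B_7$, a potential $\varphi$ of $\chi$, and $c_1>0$ such that $\varphi<c_1$ on $\overline B_3$ and $\varphi>4c_1$ near $\partial B_7$.

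Choose $c>0$ with $ch\le c_1$ on $B_7$. Let $\Theta$ be a standard regularized maximum of $\varphi-2c_1$ and $ch$, of sufficiently small width. Then $\Theta=ch$ on $B_3$, and $\Theta=\varphi-2c_1$ near $\partial B_7$. Define
$$u_t=\begin{cases}cU_t-\varphi&\text{on }B_3,\\ \Theta-\varphi&\text{on }B_7\setminus\overline B_2,\\ -2c_1&\text{outside }B_7.\end{cases}$$
This function is smooth and satisfies $\chi_{u_t}\ge0$. Outside $B_3$ it does not depend on $t$.

*The density.* At points of $B_3$ where $h>2d^\ell$, the form $dd^cU_t=dd^ch$ is bounded. Where $h<d^\ell/2$, we have $U_t=d^\ell$. In the remaining region, $h$ is comparable to $d^\ell$, $|D\mathsf M|\le C$ and $|D^2\mathsf M|\le C/h$. The chain rule therefore gives, wherever $h\le2d^\ell$,
$$0\le dd^cU_t\le C\big(d^{\ell-2}\,i\,dz_1\wedge d\bar z_1+d^{\ell(1-2/j)}\omega\big).$$
By monotonicity, homogeneity and (1.1), it follows that on $B_3$,
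$$F(\chi_{u_t})\le C\big(1+d^{\,\kappa(\ell-2)+(1-\kappa)\ell(1-2/j)}\big)\le C\big(1+|z_1|^{\ell-2\kappa-4/j}\big).$$
This is in $L^p$ by (7.1).

Finally, replace $u_t$ by $(1-\eta_t)u_t$, where $\eta_t>0$ tends to zero so fast that the $L^p$ norm of the density changes by at most $1$. These functions are admissible. They converge uniformly, and the limit equals $c|z_1|^\ell-\varphi$ on $B_1$. Hence their $C^\alpha$ norms are unbounded. ∎

### The examples

Let $\mu_1\ge\dots\ge\mu_n>0$ and $\nu=(\mu_2\cdots\mu_n)^{1/(n-1)}$.

For the Hessian operator,
$$\sigma_m(\mu)\ge\mu_1\cdots\mu_m\ge\mu_1\nu^{m-1},\qquad\sigma_m(1,t,\dots,t)\le Ct^{m-1}.$$
This gives $(D_\kappa)$ and (1.1) with $\kappa=1/m$.

For the product of $k$-fold sums, a fraction $k/n$ of the sums contain $\mu_1$, and each of these is at least $\mu_1$. By AM–GM, the geometric mean of the remaining sums is at least $\nu$. At $(1,t,\dots,t)$, the sums of the first kind are at most $k$ and the others equal $kt$. This gives both conditions with $\kappa=k/n$.

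### Proof of Corollary 3

Put $\chi=(\operatorname{tr}_\omega\omega_0)\,\omega-(n-1)\omega_0$. Then
$$(n-1)\tilde\omega=(\operatorname{tr}_\omega\chi_u)\,\omega-\chi_u.$$
So we are in the case $k=n-1$, with $\chi\in\Gamma$ and $F(\chi_u)=(n-1)\varrho^{1/n}$. Taking $p=nq$ gives
$$a_*=\min\Big\{2-\frac2n-\frac2{nq},\ 2-\frac2q\Big\}.$$
For $n\ge3$, this exceeds $1$ when $q>2$, and equals $2-2/q$ when $q\le2$. Apply Theorem 1 and Theorem 2(1). ∎

### Proof of Corollary 4

Take $\chi=\omega$, $F=\sigma_m^{1/m}$ and $p=mq$. Then $a_*$ is the stated threshold, and $a_*<1$.

We use the following result of [KN, §3]; see [Ng] for $m=n$. Suppose that smooth functions $g_j>0$ converge in $L^q$ to $g$, where $\int g\,\omega^n>0$. Then the smooth admissible solutions of
$$\omega_{u_j}^m\wedge\omega^{n-m}=e^{u_j}g_j\,\omega^n$$
converge uniformly to the unique continuous weak solution of the same equation with $g$ in place of $g_j$.

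Apply this with $g=e^{-u}\varrho$. By uniqueness, $u_j\to u$ uniformly. The densities $e^{u_j}g_j$ are then bounded in $L^q$. Theorem 1 bounds $u_j$ in $C^\alpha$, and the bound passes to $u$.

For optimality, take the uniform limits constructed in the proof of Theorem 2. The Hessian operator is weakly continuous under uniform convergence, so these limits are continuous weak solutions with densities in $L^q$. For each $\alpha>a_*$, one of them is not in $C^\alpha$. ∎
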